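# Convergence rates for the upwind scheme with BV and Sobolev velocity fields on unstructured meshes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schlichting and Seis estimated the error of the explicit upwind scheme on Cartesian meshes for velocity fields in $W^{1,p}$, $p>1$. We prove convergence rates on unstructured meshes, including the endpoint cases $W^{1,1}$ and $BV$. For bounded data the error is $O(|\log h|^{-\alpha})$ for $BV$ fields, with an explicit $\alpha(d)>0$. For $W^{1,p}$ fields it is $O(|\log h|^{-p})$, which is sharp. The main tool is a stability estimate for approximate trajectories of $BV$ fields that needs no assumption on the divergence. It also improves the known lower bound on the $BV$ cost of mixing from an inverse tower function to a power of the logarithm.

## 1. Introduction

### 1.1 Setting

Let $\Omega\subset\mathbb R^d$ be a bounded polyhedral Lipschitz domain. Put $E_p=W^{1,p}(\Omega)$ for $1<p<\infty$ and $E_1=BV(\Omega)$. We consider $\partial_t\rho+\operatorname{div}(u\rho)=0$, $\rho(0)=\rho_0$, where

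$$u\in L^1(0,T;E_p\cap L^\infty),\quad \operatorname{div}u\in L^1(L^1),\quad(\operatorname{div}u)^-\in L^1(L^\infty),\quad u\cdot\nu=0\text{ on }\partial\Omega.\tag{U}$$

By [A, DPL], applied to the extension of $u$ by zero, there is a unique regular Lagrangian flow $\phi_t$. It satisfies $(\phi_t)_\#dx\le\Lambda\,dx$, with $\Lambda=\exp\|(\operatorname{div}u)^-\|_{L^1(L^\infty)}$. The solution is $\rho(t)=(\phi_t)_\#\rho_0$. If $\operatorname{div}u=0$, then $\phi_t$ is measure preserving and a.e. invertible.

A mesh is a finite partition of $\Omega$ into polyhedral Lipschitz cells of diameter at most $h\le1/2$. Neighbouring cells $K,L$ share a flat interface $K|L$ with normal $\nu_{KL}$. As in [SS1], we assume

$$\|f\|_{L^1(\partial K)}\le C_0\big(\|\nabla f\|_{L^1(K)}+h^{-1}\|f\|_{L^1(K)}\big)\quad\text{for all }f,K.\tag{M}$$

Given $0=t^0<\dots<t^N=T$, set

$$p^n_{KL}=\frac1{|K|}\Big(\int_{t^n}^{t^{n+1}}\!\!\int_{K|L}u\cdot\nu_{KL}\Big)^+\quad(L\ne K),\qquad p^n_{KK}=1-\sum_{L\ne K}p^n_{KL}.$$

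The explicit upwind scheme starts from the cell averages $\rho_K^0$ of $\rho_0$ and reads

$$|L|\rho_L^{n+1}=\sum_K|K|\rho_K^np^n_{KL}.$$

We put $\rho_h=\rho_K^n$ on $[t^n,t^{n+1})\times K$. The CFL conditions are

$$U_n:=\int_{t^n}^{t^{n+1}}\|u\|_{L^\infty}\,dt\le C_0h,\qquad p^n_{KK}\ge\zeta.\tag{CFL}$$

Here $\zeta>0$ is fixed. On uniform Cartesian meshes we also allow $\zeta=0$.

The distances $W_1(\rho,\rho')$ and $\mathcal D_r(\rho,\rho')$ are the suprema of $\int f(\rho-\rho')$ over all $f$ for which $|f(x)-f(y)|$ is bounded by $|x-y|$ and by $\log(1+|x-y|/r)$, respectively.

### 1.2 Previous results

For $p>1$ and $\rho_0\in L^{p'}$, Schlichting and Seis proved $\mathcal D_r(\rho,\rho_h)\le C(1+\sqrt h/r)$ on Cartesian meshes [SS1]. They later proved the analogue for the implicit scheme on unstructured meshes [SS2]. These bounds give $W_1\le C|\log h|^{-1}$.

Strong convergence without a rate is known for Sobolev fields [Bo]. Logarithmic regularity of discrete solutions is known on Cartesian meshes [BJ] and on meshes with a periodic pattern [JZ]. Cortopassi [C] analyses a different, Lagrangian method on general meshes. The quantitative results all require $p>1$, and I know of no rate for the upwind scheme with general $W^{1,1}$ or $BV$ fields.

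The obstacle already appears in the continuous problem. The $BV$ well-posedness theorems of Ambrosio [A] and Bianchini–Bonicatto [BB] are qualitative. The best explicit stability modulus in terms of the $BV$ norm is due to Huysmans and Said [HS]. It concerns divergence-free fields and involves a tower of exponentials whose height grows with the norm. Bou-Rabee and Cooperman [BC] recently disproved Bressan's mixing conjecture [Br], so the estimate of Crippa and De Lellis [CDL] for $p>1$ does not extend to $p=1$.

### 1.3 New results

Throughout,

$$\beta=\frac1{36d+61},\qquad \alpha=\frac{\beta}{d(d+2)}.$$

**Theorem 1 (error estimates).** Assume (U), (M) and (CFL). Let $\gamma=p$ if $p>1$, and $\gamma=\alpha$ if $p=1$. The following hold for all $t\in[0,T]$.

**(a)** For $1<q\le\infty$,
$$W_1(\rho(t),\rho_h(t))\le C\|\rho_0\|_{L^q}|\log h|^{-\gamma(1-1/q)}.$$

**(b)** If $p>1$, then for all $r>0$,
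$$\mathcal D_r(\rho(t),\rho_h(t))\le C\|\rho_0\|_{L^{p'}}\big(1+\log(1+\sqrt h/r)\big).$$
If $p=1$, then $\mathcal D_{\sqrt h}(\rho(t),\rho_h(t))\le C\|\rho_0\|_{L^\infty}|\log h|^{1-\alpha}$.

**(c)** If $\operatorname{div}u=0$, then, with $\rho_0$ extended by zero,
$$\|\rho(t)-\rho_h(t)\|_{L^1}\le C\|\rho_0\|_{L^\infty}|\log h|^{-\gamma}+2\sup_{|z|\le h^{1/8}}\|\rho_0(\cdot+z)-\rho_0\|_{L^1}.$$

The constant $C$ depends only on $\Omega,p,C_0,\zeta$ and on upper bounds for $\Lambda$ and $\|u\|_{L^1(E_p\cap L^\infty)}$.

The case $p=1$ rests on the next theorem. We use probabilistic notation for an arbitrary finite measure $\mathbb P$. A process $(X_t)_{0\le t\le T}$ in $\mathbb R^d$ is *$\Lambda$-regular* if its paths are absolutely continuous and $\mathbb P(X_t\in A)\le\Lambda|A|$ for all $t$ and all Borel sets $A$.

**Theorem 2 (BV stability).** Let $u\in L^1(0,T;BV(\mathbb R^d;\mathbb R^d))$ with $\int_0^T|Du(t)|(\mathbb R^d)\,dt\le V$. Let $X,Y$ be $\Lambda$-regular processes such that, for some $\delta>0$,

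$$\mathbb E\int_0^T\big(|\dot X_t-u(t,X_t)|+|\dot Y_t-u(t,Y_t)|\big)\,dt\le\delta\Lambda V.$$

Then for all $R\ge R_0(d)$,

$$\mathbb P\Big(\min_t|X_t-Y_t|\le\delta,\ \max_t|X_t-Y_t|\ge R\delta\Big)\le\frac{C(d)\,\Lambda V}{(\log R)^{\alpha}}.$$

For divergence-free $u$, one may replace $\alpha$ by $\beta$ in Theorems 1 and 2.

**Corollary 3 (cost of mixing).** Let $u$ be smooth on $[0,1]\times\mathbb T^d$, and suppose the Jacobian of its flow lies in $[\kappa,1/\kappa]$. Let $A=\{0\le x_1<1/2\}$. Suppose $\phi_1(A)$ occupies a fraction between $\kappa$ and $1-\kappa$ of every ball of radius $\varepsilon\le\varepsilon_0(d,\kappa)$. Then
$$\|\nabla u\|_{L^1([0,1]\times\mathbb T^d)}\ge c(d,\kappa)|\log\varepsilon|^\alpha.$$

By [BC], Corollary 3, and hence Theorem 2, is false with exponent $1$.

**Theorem 4 (sharpness).** Let $d\ge2$, $1<p<\infty$ and $T=2$. For each small $h$ there are two pairs $(u,\rho_0)$ with the following properties. The fields are divergence free, compactly supported in $\Omega$, and bounded in $L^\infty(0,T;W^{1,p}\cap L^\infty)$ uniformly in $h$. For every discretization satisfying (M) and (CFL):

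1. the first pair has $\|\rho_0\|_{BV\cap L^\infty}\le C$ and $\|\rho(T)-\rho_h(T)\|_{L^1}\ge c|\log h|^{-p}$;
2. the second has $\rho_0\neq0$ and $W_1(\rho(T),\rho_h(T))\ge c\|\rho_0\|_{L^q}|\log h|^{-p(1-1/q)}$ for $1<q\le\infty$.

Thus the exponents in (a) and (c) are optimal for $p>1$. For $BV$ fields and bounded data, the worst-case $W_1$ error lies between two negative powers of $|\log h|$. I do not claim that $\alpha$ is optimal. The Lipschitz case with merely integrable data, covered in [SS1] on Cartesian meshes, is not treated here.

## 2. Proof of Theorem 2

A separating pair of paths crosses many scales, during disjoint time intervals. We show that during a typical crossing, the direction $\nabla u/|\nabla u|$ near the pair is weakly close to a constant matrix of rank at most one. Such a field is either a shear or a one-dimensional compression or expansion, and none of these separates mass efficiently.

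Freezing the direction of $Du$ goes back to [A], and pigeonholing over scales is used in [HS]. The monotone one-dimensional structure also plays a role in [BB]. The new device is the almost-orthogonality estimate along trajectories in Lemma 5.

In this section, implicit constants depend only on $d$.

### 2.1 Reductions and notation

By time reversal, it suffices to consider the event that $|X-Y|\le\delta$ at some time and $|X-Y|\ge R\delta$ at a later time. Restrict $\mathbb P$ to this event. We must bound the total mass $|\mathbb P|$.

Dilating space by $V^{-1/d}$ and dividing $\mathbb P$ by $\Lambda V$, we may assume $\Lambda=V=1$. We may also assume $|\mathbb P|\le1$. Otherwise the result applied to $\mathbb P/|\mathbb P|$ gives a contradiction for large $R$.

Fix a smooth radial mollifier $\eta$, supported in $\overline B_1$ and positive in $B_1$. Write $f_s$ for the spatial mollification of $f$ at scale $s$. Replacing $u$ by $u_\delta$, we may assume that $u$ is smooth in space, with total residual at most $3\delta$. Then $\mu:=|\nabla u|$ satisfies $\iint\mu\le1$, and

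$$\mathbb E\int_0^T\big(|\dot X_t-u_s(t,X_t)|+|\dot Y_t-u_s(t,Y_t)|\big)\,dt\lesssim s\qquad(s\ge\delta).\tag{1}$$

Matrices carry the Euclidean norm. Primes, as in $X'$, $\mathbb P'$ and $\mathbb E'$, refer to a second copy of the measure space.

For a closed interval $I$ and $r>0$, define the random quantity

$$\langle\Phi,f\rangle_{I,r}=\int_I\int\Phi(z)f(t,X_t+rz)\,dz\,dt.$$

With $\chi(z)=(1-|z|)^+$, let

$$m(I,r)=\langle\chi,\mu\rangle_{I,r},\qquad M(I,r)=\frac{\langle\chi,\nabla u\rangle_{I,r}}{m(I,r)},\qquad F(I,r)=\langle\eta,\nabla u\rangle_{I,r},$$

where $0/0=0$. Note that $\mathbb E\,m([0,T],r)\lesssim1$. Finally, let

$$\mathcal E(I,r)=\sup\big|\langle\Phi,\nabla u-M(I,r)\mu\rangle_{I',r}\big|.$$

The supremum runs over closed intervals $I'\subset I$ and $1$-Lipschitz functions $\Phi$ supported in $\overline B_1$. Such functions satisfy $|\Phi|\le\chi$. The supremum can be restricted to a countable family, so near-maximizers can be chosen measurably.

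### 2.2 Two lemmas

**Lemma 5.** Let $I_1,\dots,I_N$ be random closed intervals with disjoint interiors. Let $r_1\ge\delta$ and $r_{k+1}\ge2r_k$ be deterministic. Then

$$\sum_{k=1}^N\mathbb E\min\{1,\mathcal E(I_k,r_k)\}\lesssim N^{2/3}.$$

*Proof.* Write $m_k,M_k,\mathcal E_k$ for the quantities at $(I_k,r_k)$, and put $H=N^{1/3}$. Choose $\Phi_k$, $I_k'\subset I_k$ and a unit matrix $\Theta_k$ such that
$$\Theta_k:\langle\Phi_k,\nabla u-M_k\mu\rangle_{I'_k,r_k}\ge\mathcal E_k/2.$$
Set $c_k=\langle\Phi_k,\mu\rangle_{I'_k,r_k}/m_k\in[-1,1]$ and

$$\psi_k(t,z)=1_{\{m_k\le H\}}\big(1_{I'_k}(t)\Phi_k(z)-c_k1_{I_k}(t)\chi(z)\big)\Theta_k.$$

Then $|\psi_k|\le2\chi1_{I_k}$. For every sample,

$$\iint\psi_k\,\mu(t,X_t+r_kz)\,dz\,dt=0,\qquad\iint\psi_k:\nabla u(t,X_t+r_kz)\,dz\,dt\ge\tfrac12\mathcal E_k1_{\{m_k\le H\}}.\tag{2}$$

Define deterministic functions
$$\varphi_k(t,x)=r_k^{-d}\,\mathbb E\,\psi_k\big(t,(x-X_t)/r_k\big).$$
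By $1$-regularity, $|\varphi_k|\lesssim1$ and $|\nabla\varphi_k|\lesssim1/r_k$.

We claim that the pointwise variation along $X$ satisfies

$$\mathbb E\operatorname{Var}_{t\in[0,T]}\varphi_j(t,X_t)\lesssim1.\tag{3}$$

Write $\varphi_j(t,X_t)=r_j^{-d}\,\mathbb E'\psi_j'(t,(X_t-X'_t)/r_j)$. The function $\psi'_j$ has at most four jump times, and these depend only on the primed sample. At each jump time $\tau$ we have $\mathbb P(|X_\tau-X'_\tau|\le r_j)\lesssim r_j^d$. Since $|\mathbb P'|\le1$, the jumps contribute $O(1)$ to (3). The remaining variation is bounded by a constant times

$$r_j^{-d-1}\,\mathbb E\mathbb E'\!\int_0^T\!1_{\{|X_t-X'_t|\le r_j\}}|\dot X_t-\dot X'_t|\,dt\lesssim\frac{\delta}{r_j}+r_j^{-d-1}\!\int_0^T\!\!\iint_{|x-y|\le r_j}\!|u(t,x)-u(t,y)|\lesssim1.$$

This proves (3).

For $k<j$ we have

$$\iint\varphi_k:\varphi_j\,\mu=\mathbb E\iint\psi_k(t,z):(\varphi_j\mu)(t,X_t+r_kz)\,dz\,dt.$$

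By the first identity in (2), we may subtract from $\varphi_j$ its value at $(\tau,X_\tau)$ for some $\tau\in I_k$. Hence

$$\Big|\iint\varphi_k:\varphi_j\,\mu\Big|\lesssim H\,\mathbb E\operatorname*{osc}_{t\in I_k}\varphi_j(t,X_t)+\frac{r_k}{r_j}.$$

The intervals have disjoint interiors, so by (3) the sum over $k<j$ is $O(H)$. The diagonal terms are $O(1)$. Therefore $\iint|\sum_k\varphi_k|^2\mu\lesssim NH$. By (2) and Cauchy–Schwarz,

$$\sum_k\mathbb E\big[\mathcal E_k1_{\{m_k\le H\}}\big]\le2\iint\sum_k\varphi_k:\nabla u\lesssim\sqrt{NH}.$$

Adding $\sum_k\mathbb P(m_k>H)\lesssim N/H$ finishes the proof. ∎

Let $\sigma(A)$ be the distance from $A$ to the matrices of rank at most one. The function $\sigma$ is $1$-Lipschitz, and $\sigma(cA)=|c|\sigma(A)$.

**Lemma 6.** $|\sigma(F(I,r))-\sigma(F(I,r/2))|\lesssim\mathcal E(I,r)$.

*Proof.* We omit the arguments $I,r$. The smooth field $G(z)=z\int_1^2\tau^{d-1}\eta(\tau z)\,d\tau$ is supported in $\overline B_1$, and $\operatorname{div}G=2^d\eta(2\,\cdot)-\eta$. Put $f=\langle\eta,\mu\rangle$ and $a^n=\langle\nabla G_n,\mu\rangle\in\mathbb R^d$. Then

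$$F(I,r)=fM+O(\mathcal E),\qquad F(I,r/2)=\Big(f+\sum_na^n_n\Big)M+O(\mathcal E).\tag{4}$$

It therefore suffices to show $|a^n|\sigma(M)\lesssim\mathcal E$.

Integration by parts gives $\langle\partial_lG_n,\partial_ju_i\rangle=\langle\partial_jG_n,\partial_lu_i\rangle$. Thus $M_{ij}a^n_l-M_{il}a_j^n=O(\mathcal E)$. If $a^n\neq0$, multiply by $a_l^n/|a^n|$ and sum over $l$ to get

$$|a^n|M=(Ma^n)\otimes\frac{a^n}{|a^n|}+O(\mathcal E).$$

This is the required bound. ∎

### 2.3 Choice of a good scale

Choose an integer $\ell$ such that $\theta=2^{-\ell}$ satisfies $\theta\le(\log R)^{-\beta}<2\theta$. By taking $R_0$ large, we may assume that $\theta$ is as small as needed. Set

$$s=\theta^3,\qquad\lambda=\theta^{1/(d(d+2))},\qquad r_k=\theta^{-k-2}\delta\quad(k\ge0).$$

Let $N=n^6$ be the largest sixth power with $r_N\le R\delta$. Then $N\gtrsim(\log R)/\ell$.

Starting from the first time at which $|X-Y|\le\delta$, let $\tau_k$ be the first later time at which $|X-Y|=r_k/20$. For $1\le k\le N$ put

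$$I_k=[\tau_{k-1},\tau_k],\qquad\epsilon_k=\mathcal E(I_k,r_k)+\sigma(F(I_k,r_k)).$$

Let $\bar k$ be the least multiple of $n$ with $\bar k\ge k$. By Lemma 6,

$$\epsilon_k\lesssim|F(I_k,r_{\bar k})|+\sum_{i=0}^{n\ell}\mathcal E(I_k,2^ir_k).$$

For each of the $N/n$ values $j$ of $\bar k$, disjointness of the intervals gives $\mathbb E\sum_{\bar k=j}|F(I_k,r_j)|\le1$. Applying Lemma 5 for each $i$, we obtain

$$\frac1N\sum_k\mathbb E\min\{1,\epsilon_k\}\lesssim\frac1n+n\ell N^{-1/3}\lesssim\ell^{7/6}(\log R)^{-1/6}\lesssim\theta^{6d+10}.$$

Define also

$$e_k=r_k^{-1}\int_0^T\big(|\dot X_t-u_{sr_k}(t,X_t)|+|\dot Y_t-u_{sr_k}(t,Y_t)|\big)\,dt,$$

$$\tilde e_k=r_k^{-d-1}\,\mathbb E'\int_0^T1_{\{|X'_t-X_t|\le r_k\}}|\dot X'_t-u_{sr_k}(t,X'_t)|\,dt.$$

Since $sr_k\ge\delta$, estimate (1) and $1$-regularity give $\mathbb E(e_k+\tilde e_k)\lesssim\theta^3$. By Markov's inequality, there is a deterministic $k$ for which the event

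$$\mathcal G=\{m(I_k,r_k)\le\theta^{-1},\ \epsilon_k\le\theta^{6d+9},\ e_k\le\theta,\ \tilde e_k\le\theta^2\}$$

satisfies $\mathbb P(\mathcal G^c)\lesssim\theta$. Fix this $k$, and write $r=r_k$ and $I=I_k=[t_0,t_1]$.

Since $\theta\le\lambda\le(\log R)^{-\alpha}$, it remains to prove that $\mathbb P(\mathcal G)\lesssim\lambda$.

### 2.4 The relative motion is nearly one-dimensional

Fix a sample in $\mathcal G$, and put

$$w(t,z)=\frac{u(t,X_t+rz)-\dot X_t}{r},\qquad Z=\frac{Y-X}{r}.$$

Then $|Z(t_0)|\le\theta$, and $|Z|\le1/20=|Z(t_1)|$ on $I$.

Choose $b,\xi\in\mathbb R^d$ with $|\xi|=1$ and $|M-b\otimes\xi|=\sigma(M)$, where $M=M(I,r)$. By (4), $\sigma(M)\langle\eta,\mu\rangle_{I,r}\lesssim\epsilon_k$. Also $\eta\gtrsim1$ on $\overline B_{3/4}$. So for all intervals $I'\subset I$ and Lipschitz $\Phi$ supported in $\overline B_{3/4}$,

$$\Big|\int_{I'}\!\int\Phi\,\big(\nabla w-|\nabla w|\,b\otimes\xi\big)\Big|\lesssim\theta^{6d+9}\operatorname{Lip}\Phi.\tag{5}$$

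Let $s\le\varsigma\le1/4$. Let $z_1,z_2$ be absolutely continuous paths in $\overline B_{1/2}$, defined on a subinterval of $I$ and of length $\lesssim\theta^{-3d-1}$. Put

$$D=z_2-z_1,\qquad a(t)=\int_0^1|\nabla w|_\varsigma(t,z_1+yD)\,dy\ge0.$$

We claim that on every subinterval $I'$ of their domain,

$$\Big|\int_{I'}\big(w_\varsigma(t,z_2)-w_\varsigma(t,z_1)-a\,(D\cdot\xi)\,b\big)\,dt\Big|\le\theta.\tag{6}$$

To see this, let
$$\Gamma(t,z)=\int_{t_0}^t(\nabla w-|\nabla w|\,b\otimes\xi)_\varsigma(\tau,z)\,d\tau.$$
By (5), $|\Gamma|+|\nabla\Gamma|\lesssim\theta^{6d+9}s^{-d-2}=\theta^{3d+3}$ on $I\times\overline B_{1/2}$. The integrand in (6) equals $\int_0^1(\partial_t\Gamma)(t,z_1+yD)\,D\,dy$. Integrating by parts in $t$ bounds the left side of (6) by $C\theta^{3d+3}\theta^{-3d-1}\le\theta$.

Call a path $z$ in $\overline B_{1/2}$, defined on a subinterval of $I$, *admissible* if $\int|\dot z-w_s(t,z)|\,dt\le\theta$. Because $e_k\le\theta$, both $0$ and $Z$ are admissible on $I$. Every admissible path has length at most

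$$2\theta+\int_I\sup_{B_{1/2}}|\nabla w_s|\,dt\lesssim\theta+s^{-d}m(I,r)\lesssim\theta^{-3d-1}.$$

Hence (6) applies with $\varsigma=s$. For the difference $D$ of two admissible paths there is a function $a\ge0$ such that

$$\Big|D(\tau')-D(\tau)-b\int_\tau^{\tau'}a\,D\cdot\xi\,dt\Big|\le3\theta\qquad(\tau<\tau').\tag{7}$$

### 2.5 Separation in the direction $\xi$ creates a near-vacuum

Let $\pi_t$ be the law of $X_t$. Let $S_t$ be the deterministic set of centres of half-balls of radius $\lambda r$ whose $\pi_t$-measure is at most $C_*\theta r^d$. Here $C_*=C_*(d)$ is a large constant.

**Lemma 7.** On $\mathcal G$, if $t\in I$ and $|Z(t)\cdot\xi|>\lambda$, then $X_t\in S_t$.

*Proof.* Changing the signs of both $b$ and $\xi$, we may assume $Z(t)\cdot\xi>\lambda$. Recall that $\theta\ll\lambda$.

By (7), $|Z(t)-cb|\le4\theta$ for some scalar $c$. Thus $|c||b|\le1/20+4\theta$ and $|c||b\cdot\xi|\ge\lambda-4\theta$, which gives

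$$|b|\le\frac{|b\cdot\xi|}{10\lambda}.\tag{8}$$

Next apply (7) to $Z$, from the last time before $t$ at which $Z\cdot\xi=\theta$. This shows that $b\cdot\xi>0$.

Let $D$ be a difference of admissible paths. By (7), $|D\cdot\xi|$ can now decrease by at most $3\theta$ over any interval on which $D\cdot\xi$ has a fixed sign. Apply this from $\tau$ to the next zero of $D\cdot\xi$, or to $t$ if there is none. We obtain

$$D(t)\cdot\xi\ge0\quad\Longrightarrow\quad-3\theta\le D(\tau)\cdot\xi\le D(t)\cdot\xi+3\theta\quad(\tau\le t).\tag{9}$$

Keep the unprimed sample fixed, and consider $z=(X'-X)/r$. Since $\tilde e_k\le\theta^2$, outside a set of $\mathbb P'$-measure at most $\theta r^d$ we have

$$\int_0^T1_{\{|z|\le1\}}|\dot z-w_s(\tau,z)|\,d\tau\le\theta.$$

Take such a path with $|z(t)|\le\lambda$ and $z(t)\cdot\xi\ge0$. Let $[t',t]\subset I$ be the maximal interval ending at $t$ on which $|z|\le1/2$. The path $z$ is admissible there.

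By (9), $|(z(t)-z(\tau))\cdot\xi|\le\lambda+3\theta$ on this interval. By (7) and (8),

$$|z(t)-z(\tau)|\le\frac{\lambda+6\theta}{10\lambda}+3\theta\le\frac15.$$

So $|z|$ never reaches $1/2$, and $t'=t_0$.

Applying (9) to $z$ and to $Z-z$ gives $-3\theta\le z(t_0)\cdot\xi\le4\theta$. Hence $X'_{t_0}$ lies in a fixed slab of volume $\lesssim\theta r^d$. By $1$-regularity, these paths have $\mathbb P'$-measure $\lesssim\theta r^d$.

The half-ball $X_t+r\{|z|\le\lambda,\ z\cdot\xi\ge0\}$ therefore has $\pi_t$-measure at most $C_*\theta r^d$. ∎

**Lemma 8.** $\pi_t(S_t\cap B_r(y))\lesssim\lambda^{d+1}r^d$ for all $t$ and $y$.

*Proof.* Choose $O(1)$ unit vectors $e$ such that every half-space through the origin contains one of the cones $\mathcal C_e=\{z:z\cdot e\ge|z|/2\}$. Then $S_t$ is covered by the closed sets

$$S^e=\{x:\ \pi_t\big(x+(\mathcal C_e\cap B_{\lambda r})\big)\le C_*\theta r^d\}.$$

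Cover $B_r(y)$ by $O(\lambda^{-1}\theta^{-(d-1)/d})$ closed cylinders parallel to $e$. Take them of height $\lambda r/2$ and base diameter $\theta^{1/d}r\le\lambda r/2$.

In a cylinder that meets $S^e$, let $x$ be a point of the intersection minimizing $x\cdot e$. The part of the cylinder at least $\theta^{1/d}r$ above $x$ lies in $x+(\mathcal C_e\cap B_{\lambda r})$. The remaining part above $x$ has volume $\lesssim\theta r^d$. So $S^e$ has $\pi_t$-measure $\lesssim\theta r^d$ in each cylinder.

Summing gives the bound $\lambda^{-1}\theta^{1/d}r^d=\lambda^{d+1}r^d$. ∎

### 2.6 Conclusion

On $\mathcal G$, let $\hat Z=(Z\cdot\xi)\xi$. Since $(Z-\hat Z)\cdot\xi=0$, estimate (6) with $\varsigma=\lambda$ gives
$$\Big|\int_I\big(w_\lambda(t,Z)-w_\lambda(t,\hat Z)\big)\,dt\Big|\le\theta.$$
As $|Z(t_1)-Z(t_0)|\ge1/20-\theta$, it follows that

$$\frac1{20}-2\theta\le\int_I\big(|\dot Z-w_\lambda(t,Z)|+|w_\lambda(t,0)|\big)\,dt+\int_I|w_\lambda(t,\hat Z)-w_\lambda(t,0)|\,dt.$$

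By (1), the first integral has expectation $\lesssim\lambda$.

In the second integral, distinguish the times with $|\hat Z|\le\lambda$ from those with $|\hat Z|>\lambda$. By Lemma 7, the integrand is at most a constant times

$$\lambda\,(\lambda r)^{-d}\int_{B_{2\lambda r}(X_t)}\mu(t,y)\,dy\;+\;1_{S_t}(X_t)\,(\lambda r)^{-d}\int_{B_r(X_t)}\mu(t,y)\,dy.$$

Integrate this over $[0,T]$ and take the expectation. The first term contributes $O(\lambda)$ by $1$-regularity. By Lemma 8, the second contributes

$$(\lambda r)^{-d}\iint\mu(t,y)\,\pi_t(S_t\cap B_r(y))\,dy\,dt\lesssim\lambda.$$

Thus $\mathbb P(\mathcal G)\lesssim\lambda$, which proves Theorem 2.

If $\operatorname{div}u=0$, then $\operatorname{tr}M=0$, so $|b\cdot\xi|\lesssim\sigma(M)$. We may then replace $b$ by $b-(b\cdot\xi)\xi$ in (5), and (7) gives $|Z\cdot\xi|\le4\theta$. Section 2.5 becomes unnecessary, and the last step works with $\lambda=4\theta$. This gives the exponent $\beta$. ∎

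**Proof of Corollary 3.** Lift the flow to $\mathbb R^d$. Let $y$ have Lebesgue measure on $[0,n]^d$ as its law, and let $z$ be independent and uniform in $B_1$. The paths
$$X_t=\phi_t\phi_1^{-1}(y),\qquad Y_t=\phi_t\phi_1^{-1}(y+\varepsilon z)$$
are $\kappa^{-2}$-regular, and $|X_1-Y_1|\le\varepsilon$.

On a set of measure at least $\kappa n^d$, exactly one of $X_0,Y_0$ lies in $A$. The set where $\operatorname{dist}(X_0,\partial A)\le\kappa^2/8$ has measure at most $\kappa n^d/2$. Hence $|X_0-Y_0|\ge\kappa^2/8$ on a set of measure at least $\kappa n^d/2$.

All paths stay in a neighbourhood of $[0,n]^d$ whose width is independent of $n$. Cutting $u$ off outside it gives $V\le n^d\|\nabla u\|_{L^1}+O(n^{d-1})$. Apply Theorem 2 with $\delta=\varepsilon$ and $R=\kappa^2/(8\varepsilon)$, and let $n\to\infty$. ∎

## 3. The Markov chain of the scheme

In Sections 3 and 4, constants have the dependence stated in Theorem 1. Extend $u$ to $\mathbb R^d$, by zero if $p=1$ and by a compactly supported Sobolev extension if $p>1$.

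By (M), $|\partial K|\lesssim|K|/h$. The isoperimetric inequality then gives $|K|\gtrsim h^d$. Let $x_K$ and $x_{KL}$ be the barycentres of $K$ and $K|L$. Let $u_K(t)$ be the mean of $u(t)$ over $K$, and put $g_K(t)=|Du(t)|(B_{2h}(x_K))/|K|$.

Condition (M) extends to $BV$ by strict approximation. Combined with Poincaré's inequality on the balls $B_{2h}(x_K)$, which have bounded overlap, it gives

$$\frac1{|K|}\int_{\partial K}|u-u_K|\lesssim g_K,\qquad\int_0^T\sum_K|K|g_K\,dt\lesssim1.\tag{10}$$

The normal traces on the two sides of an interface agree, because $\operatorname{div}u\in L^1$.

Following [DL, SS1], let $x$ have Lebesgue measure on $\Omega$ as its law. Let $(J^n)$ be the Markov chain with transitions $p^n_{KL}$, started in the cell containing $x$. Then

$$|K|\rho_K^n=\mathbb E\big[\rho_0(x)1_{\{J^n=K\}}\big].\tag{11}$$

By the divergence theorem,

$$c_L^n:=\sum_K\frac{|K|}{|L|}p^n_{KL}=1-\frac1{|L|}\int_{t^n}^{t^{n+1}}\!\!\int_L\operatorname{div}u\le\exp\int_{t^n}^{t^{n+1}}\|(\operatorname{div}u)^-\|_{L^\infty}\,dt.\tag{12}$$

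Hence $\mathbb P(J^n=K)\le\Lambda|K|$, with equality if $\operatorname{div}u=0$. Put $J_t=J^n$ on $[t^n,t^{n+1})$, and

$$\Xi_t=x+\int_0^tu_{J_\tau}(\tau)\,d\tau,\qquad\mathcal N=2h+\sup_t|\Xi_t-x_{J_t}|.$$

**Proposition 9.** $\mathbb E\,\mathcal N\lesssim\sqrt h$.

On a general mesh the drift of the chain is not consistent with $u$, which is the obstacle noted in [SS1]. We split the noise into a forward and a backward martingale, in the spirit of [LZ]. Time reversal and face barycentres were used for Lipschitz fields in [DL].

*Proof.* Assume first that $\zeta>0$. Define

$$a_K^n=\sum_{L\ne K}p^n_{KL}(x_{KL}-x_K),\qquad b_K^n=\sum_{L\ne K}\frac{|L|}{|K|}p^n_{LK}(x_K-x_{KL}),\qquad v_K^n=a_K^n+b_K^n.$$

Let $\Sigma$ range over the interfaces and flat boundary faces of $K$, with barycentres $x_\Sigma$. By the no-flux condition,

$$v_K^n=\frac1{|K|}\sum_\Sigma(x_\Sigma-x_K)\int_{t^n}^{t^{n+1}}\!\!\int_\Sigma u\cdot\nu.$$

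For a constant vector $v$,
$$\sum_\Sigma(x_\Sigma-x_K)\int_\Sigma v\cdot\nu=\int_{\partial K}(y-x_K)\,v\cdot\nu=|K|v.$$
Thus (10) yields

$$\Big|v_K^n-\int_{t^n}^{t^{n+1}}u_K\,dt\Big|\lesssim h\int_{t^n}^{t^{n+1}}g_K\,dt.\tag{13}$$

We also have

$$\sum_{L\ne K}\Big(p^n_{KL}+\frac{|L|}{|K|}p^n_{LK}\Big)\lesssim\frac{U_n}h,\qquad|a_K^n|+|b_K^n|\lesssim U_n.\tag{14}$$

Define increments

$$\hat m^n_{KL}=\begin{cases}x_L-x_{KL},&K\ne L,\\-b_L^n/p^n_{LL},&K=L,\end{cases}\qquad m^n_{KL}=x_L-x_K-v_K^n-\hat m^n_{KL}.$$

Direct substitution gives

$$\sum_Lp^n_{KL}m^n_{KL}=0,\qquad\sum_K|K|p^n_{KL}\hat m^n_{KL}=0.\tag{15}$$

Both increments are $O(h)$ for neighbouring cells. For $K=L$ they are $O(U_n)$, because $p^n_{KK}\ge\zeta$.

By (14) and (15), $\sum_{j<n}m^j_{J^jJ^{j+1}}$ is a martingale whose increments have conditional variance $\lesssim hU_j$. Doob's inequality bounds the $L^2$ norm of its maximum by $C\sqrt h$.

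For $\hat m$, let $\hat{\mathbb P}$ be the law of the chain that starts at time $N$ from the weights $|K|$ and runs backwards with transitions
$$\hat p^n_{LK}=\frac{|K|p^n_{KL}}{|L|c_L^n}.$$
Note that $c^n_L\ge p^n_{LL}\ge\zeta$. By (14) and (15), $\sum_{j\ge n}\hat m^j_{J^jJ^{j+1}}$ is a $\hat{\mathbb P}$-martingale in reversed time, with the same variance bound. Moreover,

$$|K_0|\prod_{n<N}p^n_{K_nK_{n+1}}=|K_N|\prod_{n<N}\hat p^n_{K_{n+1}K_n}c^n_{K_{n+1}}.$$

By (12), the law of $(J^n)$ is therefore at most $\Lambda\hat{\mathbb P}$. So the maximum of the partial sums of $\hat m$ is also $O(\sqrt h)$ in $L^2(\mathbb P)$.

Finally,
$$x_{J^n}-x_{J^0}=\sum_{j<n}\big(v^j_{J^j}+m^j_{J^jJ^{j+1}}+\hat m^j_{J^jJ^{j+1}}\big).$$
By (13) and (10), replacing the drifts by $\int u_{J_\tau}d\tau$ costs $O(h)$ in expectation. Also $|x-x_{J^0}|\le h$, and $\Xi$ moves by at most $U_n\lesssim h$ in one step. This proves the claim for $\zeta>0$.

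On a Cartesian mesh, take instead $\hat m=0$ and, as in [SS1],

$$v_K^n=\sum_Lp^n_{KL}(x_L-x_K)=\sum_\Sigma\nu_\Sigma\Big(\frac1{|\Sigma|}\int_{t^n}^{t^{n+1}}\!\!\int_\Sigma u\cdot\nu_\Sigma\Big)^+.$$

Since $\sum_\Sigma\nu_\Sigma(v\cdot\nu_\Sigma)^+=v$ and $|\Sigma|\ge|K|/h$, estimate (13) still holds. Only the forward martingale is needed, so $\zeta=0$ is allowed. ∎

## 4. Proof of Theorem 1

**Proposition 10.** On a possibly enlarged space, let $x'$ have Lebesgue measure on $\Omega$ as its law, and put $X_t=\phi_t(x')$. Suppose $X_\tau\in J_\tau$ for some fixed $\tau$. Let $\Delta=2h+\sup_t|X_t-x_{J_t}|$. Then

$$\mathbb P(\Delta\ge R\sqrt h)\lesssim(\log R)^{-\gamma}\qquad(R>1).\tag{16}$$

If $p>1$, then also $\|\log(1+\Delta/\sqrt h)\|_{L^p(\mathbb P)}\lesssim1$.

*Proof.* Note that $|X_\tau-\Xi_\tau|\le\mathcal N$.

*The case $p>1$.* We argue as in [CDL]. Let $g^*$ be the Hardy–Littlewood maximal function of $|\nabla u|$, and let $g_K^*$ be its mean over $K$. For a.e. $y,z$,
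$$|u(y)-u(z)|\lesssim|y-z|\,(g^*(y)+g^*(z)).$$
Averaging over $z\in J_t$ gives

$$|\dot X_t-\dot\Xi_t|\lesssim(|X_t-\Xi_t|+\mathcal N)\big(g^*(t,X_t)+g^*_{J_t}(t)\big).$$

Gronwall's lemma, in both directions from $\tau$, gives $\Delta\le2\mathcal Ne^Q$, where $Q=C\int_0^T(g^*(t,X_t)+g^*_{J_t}(t))\,dt$. The density bounds and the maximal theorem give $\|Q\|_{L^p}\lesssim1$. By Proposition 9, $\log(1+2\mathcal N/\sqrt h)$ is bounded in $L^p$. This proves the $L^p$ bound, and (16) follows from Chebyshev's inequality.

*The case $p=1$.* We may assume that $R$ is large. Put $\delta=\sqrt{Rh}$. By Proposition 9, $\mathbb P(\mathcal N>\delta)\lesssim R^{-1/2}$. Restrict $\mathbb P$ to $\{\mathcal N\le\delta\}$.

Let $Y_t=\Xi_t+\delta z$, with $z$ independent and uniform in $B_1$. The density of $Y_t$ at $y$ is at most
$$|B_\delta|^{-1}\,\mathbb P(|x_{J_t}-y|\le2\delta)\le3^d\Lambda.$$
Similarly,

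$$\mathbb E|\dot Y_t-u(t,Y_t)|\le\frac{\Lambda}{|B_\delta|}\sum_K\int_K\int_{B_{2\delta}(x_K)}|u(t,y')-u(t,y)|\,dy\,dy'\lesssim\delta\,|Du(t)|(\mathbb R^d).$$

Furthermore, $|X_\tau-Y_\tau|\le2\delta$. If $\Delta\ge R\sqrt h$, then $\max_t|X_t-Y_t|\ge(\sqrt R-2)\delta$. Theorem 2, with $C\delta$ in place of $\delta$, now gives (16). ∎

**Proof of Theorem 1.** Fix $t$. Given $x$ and the chain, choose $y$ uniformly in $J_t$. By (11),

$$\int f\,(\rho(t)-\rho_h(t))=\mathbb E\big[\rho_0(x)\big(f(\phi_t(x))-f(y)\big)\big].\tag{17}$$

Apply Proposition 10 with $x'=x$ and $\tau=0$. Then $|\phi_t(x)-y|\le\Delta\lesssim1$, and (16) gives

$$\mathbb P(\Delta\ge h^{1/4})\lesssim|\log h|^{-\gamma}.\tag{18}$$

(a) By (18), $\|\Delta\|_{L^{q'}}\lesssim|\log h|^{-\gamma/q'}$. Apply Hölder's inequality in (17).

(b) For $p>1$, use Hölder's inequality in (17) together with
$$\log(1+\Delta/r)\le\log(1+\Delta/\sqrt h)+\log(1+\sqrt h/r).$$
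For $p=1$, integrate (16) over $0<\log R\lesssim|\log h|$. This gives $\mathbb E\log(1+\Delta/\sqrt h)\lesssim|\log h|^{1-\alpha}$.

(c) If $\operatorname{div}u=0$, then $y$ has Lebesgue measure as its law, and so does $x'=\phi_t^{-1}(y)$. We have $\rho_h(t,y)=\mathbb E[\rho_0(x)\mid y]$ and $\rho(t,y)=\rho_0(x')$. Therefore

$$\|\rho(t)-\rho_h(t)\|_{L^1}\le\mathbb E|\rho_0(x)-\rho_0(x')|.$$

Proposition 10 applies to this $x'$ with $\tau=t$. Thus $|x-x'|\le\Delta$, and (18) holds.

Let $f$ be the mollification of $\rho_0$ at scale $h^{1/8}$, so that $\operatorname{Lip}f\lesssim h^{-1/8}\|\rho_0\|_{L^\infty}$. Then

$$\mathbb E|\rho_0(x)-\rho_0(x')|\le2\|\rho_0-f\|_{L^1}+C\|\rho_0\|_{L^\infty}\big(h^{1/8}+|\log h|^{-\gamma}\big).$$

This proves (c). ∎

## 5. Proof of Theorem 4

We use the following result of Alberti, Crippa and Mazzucato [ACM1, ACM2]. For $d\ge2$ there are:

- a smooth divergence-free field $v$ on $[0,\infty)\times\mathbb R^d$, bounded and Lipschitz in space uniformly in time;
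- a smooth, bounded, nonzero solution $\vartheta$ of its continuity equation, with mean zero and $\|\vartheta(t)\|_{H^{-1}}\le Ce^{-c_1t}$ for some $c_1>0$.

Both are supported in a fixed ball.

A nonzero integrable function has nonzero integral over some half-space. After a rigid motion and a dilation, we may therefore assume that the supports lie in $B_{1/2}$ and that
$$\kappa:=\int\operatorname{sign}(z_1)\,\vartheta(0,z)\,dz\ne0.$$
Assume also that $0\in\Omega$.

Put $b=\max\{1,p/d\}<p$ and

$$S=\frac3{c_1}|\log h|,\qquad\lambda=S^{-b},\qquad a=S^{-(p-b)/(d-1)}\ge\lambda.$$

Let $x^1,\dots,x^n$ be the points of $\lambda\mathbb Z^d$ in $\{x_1=0,\ |x|\le a\}$. Then $n\lambda^d\asymp\lambda a^{d-1}=S^{-p}$. For $t\in[0,1]$ define

$$\bar u(t,x)=S\lambda\sum_iv\Big(St,\frac{x-x^i}\lambda\Big),\qquad\bar\rho(t,x)=\sum_i\vartheta\Big(St,\frac{x-x^i}\lambda\Big).$$

The summands have disjoint supports. So $\bar\rho$ is transported by $\bar u$, and

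$$\|\bar u(t)\|_{W^{1,p}\cap L^\infty}\lesssim1,\qquad\|\bar\rho(0)\|_{BV\cap L^\infty}\lesssim1,\qquad\|\bar\rho(t)\|_{L^q}\asymp S^{-p/q}.$$

The decay of $\vartheta$ gives $|\int\bar\rho(1)f|\lesssim h^3\|f\|_{W^{1,\infty}}$.

Let $\Pi$ denote cell averaging. The function $f=\operatorname{sign}\Pi\bar\rho(1)$ satisfies $|Df|(\mathbb R^d)\le\sum_K|\partial K|\lesssim1/h$. Mollifying it at scale $h^2$, we find

$$\|\Pi\bar\rho(1)\|_{L^1}=\int\bar\rho(1)f\lesssim h^2h^{-1}+h^3h^{-2}\lesssim h.\tag{19}$$

**The first pair.** Take $\rho_0=\bar\rho(0)$, with $u=\bar u$ on $[0,1]$ and $u=0$ afterwards. Since $\rho_h(2)$ is constant on cells, (19) gives

$$\|\rho(2)-\rho_h(2)\|_{L^1}\ge\tfrac12\|\bar\rho(1)-\Pi\bar\rho(1)\|_{L^1}\gtrsim S^{-p}.$$

**The second pair.** Take $\rho_0=\bar\rho(1)$ and $u(t)=-\bar u(1-t)$ on $[0,1]$. Then $\rho(1)=\bar\rho(0)$. By (19) and the $L^1$ stability of the scheme, $\|\rho_h(2)\|_{L^1}\lesssim h$.

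On $[1,2]$ take $u=(\partial_2\psi,-\partial_1\psi,0,\dots,0)$. Here $\psi=\varepsilon x_1x_2|x|^{-s}$ on a ball $B_{2r_*}\Subset\Omega$, cut off smoothly outside it. The constants are $s=1/p$ and $\varepsilon=r_*^s/s$. This field is bounded, and it lies in $W^{1,p}$ because $sp<d$.

Along its trajectories in $B_{2r_*}$, the quantity $|x_2|$ is nonincreasing and $x_3,\dots,x_d$ are constant. Moreover,

$$\frac d{dt}\log|x_1|=\varepsilon|x|^{-s}\Big(1-s\frac{x_2^2}{|x|^2}\Big),\qquad\text{so}\qquad\frac d{dt}|x_1|^s\le r_*^s.$$

Fix $z\in B_{1/2}$ with $z_1\ne0$, and start at $x^i+\lambda z$ at time $1$. For small $h$ the trajectory stays in $B_{2r_*}$, with $|(x_2,\dots,x_d)|\le2a$.

It reaches $|x_1|=\sqrt a$ within time $O\big(a^{s/2}|\log(\lambda|z_1|)|\big)=o(1)$. From then on, $\frac d{dt}|x_1|^s=r_*^s(1+o(1))$. Hence $x_1(2)\to r_*\operatorname{sign}z_1$ as $h\to0$, uniformly in $i$. By dominated convergence,

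$$\int x_1\,\rho(2,x)\,dx=n\lambda^d\,(r_*\kappa+o(1)).$$

Testing with $\pm x_1$ gives

$$W_1(\rho(2),\rho_h(2))\gtrsim S^{-p}\asymp\|\rho_0\|_{L^q}|\log h|^{-p(1-1/q)}.\qquad∎$$
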